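\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathbf{R}}

\title{Decomposing a K\"ahler surface by the Calabi flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We show that on any compact K\"ahler surface, and from any initial metric, the
Calabi flow subconverges to a union of extremal pieces and a part which collapses
with bounded geometry outside a set of small volume. The main step is a sharp
bound on the volume of the region of high curvature in a K\"ahler manifold. It
needs no control of the Ricci curvature, the Sobolev constant or the volume of
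balls.
\end{abstract}

\section{Introduction}

A K\"ahler metric is \emph{extremal} if its scalar curvature $S$ satisfies
$\D S=0$, where $\D=\bar\partial\nabla^{1,0}$. These are the critical points of
the Calabi functional $\int S^2$, and Calabi~\cite{Cal82} proposed to find them
by evolving the K\"ahler potential according to $\partial_t\varphi=S-\hat S$,
where $\hat S$ is the average of $S$. Many K\"ahler classes contain no extremal
metric. For these Donaldson~\cite{Don02}, \cite{Don04} suggested a picture
resembling the geometrisation of three-manifolds: the flow should cut the
manifold into pieces carrying complete extremal metrics, together with a part
that collapses. Sz\'ekelyhidi~\cite{Sze09} confirmed this for symmetric metrics
on a ruled surface over a genus two curve, where cusps and collapsing both occur.

Much more is now known about the flow. It can become singular in finite time in
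high dimensions~\cite{OAI26}, but on surfaces it exists for all
time~\cite{LT26}. Whenever it exists for all time it minimises the Calabi
functional (see Xia~\cite{Xia21}), and for unstable polarisations
Hisamoto~\cite{His26} has shown that the infimum equals Donaldson's lower
bound~\cite{Don05}. The geometry of the flow on surfaces has been studied by
Chen-He~\cite{CH12}, Li-Wang-Zheng~\cite{LWZ26} and Li-Wang~\cite{LW26} in
situations where the Sobolev constant is uniformly bounded. Such a bound excludes
both cusps and collapsing, so it fails in Sz\'ekelyhidi's unstable examples.

In this paper we obtain the decomposition on every K\"ahler surface, with no
assumption on the K\"ahler class or the initial metric. By an \emph{orbifold end}
we mean an end at finite distance whose annuli, after rescaling, converge to
those of a flat cone $\R^{2n}/\Gamma$ as we approach the vertex. Here $\Gamma$ is
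a finite group, possibly trivial, acting freely on the unit sphere.

\begin{thm}\label{thm:main}
Let $g_t$ be the Calabi flow on a compact K\"ahler surface $X$, starting from any
smooth K\"ahler metric. There are a constant $C$ and a set $T\subset[0,\infty)$
of finite measure, such that every sequence $t_i\to\infty$ outside $T$ has a
subsequence along which the metrics $g_i=g_{t_i}$ behave as follows.
\begin{enumerate}
\item There are a smooth extremal K\"ahler surface $(M,g)$ of finite volume, an
exhaustion of $M$ by open sets $M_i$, and embeddings $f_i:M_i\to X$ under which
the metrics and complex structures converge in $C^{1,\alpha}_{loc}$ to those of
$M$. We allow $M$ to be empty or to have countably many components.
\item Almost every geodesic in $M$ is defined for all time. There is a positive
Lipschitz function $\rho$ on $M$ such that $\rho^{-2}g$ is complete and
$|\Rm|\leqslant C\rho^{-2}$. For each $\epsilon>0$ the set where the injectivity
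radius is at least $\epsilon\rho$ lies in the union of a compact set and finitely
many orbifold ends.
\item For each $r>0$ there are sets $Z_i\subset X$ with
$\limsup\Vol Z_i\leqslant Cr^4$ such that $Y_i=X\setminus(f_i(M_i)\cup Z_i)$
collapses with bounded geometry. Namely, if $x_i\in Y_i$ then
$\Vol B(x_i,r)\to0$, and there are local diffeomorphisms from a fixed ball, with
images containing $B(x_i,r)$, under which the $g_i$ subconverge in $C^{1,\alpha}$
to an extremal metric with a non-zero holomorphic Killing field. For large $i$ a
neighbourhood of $Y_i$ carries an $F$-structure of positive rank.
\end{enumerate}
\end{thm}

So at infinity the pieces either collapse with locally bounded curvature, as a
cusp does, or close up at orbifold points. In particular they have no cone
singularities along curves. The theorem falls short of the full conjectural
picture in three ways. We do not exclude a collapsing end at finite distance, so
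completeness is proved only for almost every geodesic. We do not show that there
are finitely many pieces, and we do not show that they are independent of the
subsequence.

The proof rests on an estimate which holds in all dimensions. Let $\sigma(x)$ be
the largest radius, at most 1, of a Euclidean ball which can be \emph{immersed}
around $x$ so that the metric is $C^1$-close to the Euclidean one
(Definition~\ref{defn:chart}). It is small where the curvature is large, but it
is not affected by short loops.

\begin{thm}\label{thm:volume}
Let $X$ be a compact K\"ahler manifold of dimension $n\geqslant2$, and let
\[ E=\int_X\left(1+|\Rm|^n+|\D S|^n\right)dV. \]
There is a constant $C$ depending only on $n$ such that for all $r>0$
\[ \Vol\{\sigma\leqslant r\}\leqslant CE\,r^{2n}. \]
\end{thm}

When $n=2$ the Calabi flow controls $E$ at most times. The exponent is sharp, as
the metrics of Arezzo-Pacard~\cite{AP06} on small blow-ups show. For Einstein
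four-manifolds Cheeger-Tian~\cite{CT06} proved that a small $L^2$-norm of the
curvature on a ball gives a pointwise curvature bound, however collapsed the ball
is. This is false for extremal surfaces, which is why we estimate volumes
instead. Indeed, take the scalar-flat product of a sphere of curvature $\lambda$
and a curve of curvature $-\lambda$ with a very thin collar. A unit ball in the
collar has arbitrarily small $\int|\Rm|^2$, however large $\lambda$ is.

Theorem~\ref{thm:volume} also gives a compactness theorem for extremal metrics
(Theorem~\ref{thm:compact}). Orbifold compactness under a bound on the Sobolev
constant is due to Tian-Viaclovsky~\cite{TV05} and Chen-Weber~\cite{CW11}, and
was extended to cone metrics by Zhang-Zhou~\cite{ZZ26}. Chen and Weber asked
whether some version survives without the Sobolev bound (Problem~2.5 in the arXiv
version of~\cite{CW11}), and our result gives one. Decompositions into thick and
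thin parts under subcritical integral curvature bounds go back to
Yang~\cite{Yan92} and Anderson~\cite{And97}. Our difficulty is that the norm of
the curvature in $E$ is scale invariant.

In Section~\ref{sec:charts} we discuss immersed charts, which were used by
Petersen-Wei-Ye~\cite{PWY99}. We replace $\sigma$ by a comparable function
$\rho$, similar to the curvature scale in~\cite{CT06}. In Section~\ref{sec:flat}
we show that $\rho^{2-2n}$ is almost subharmonic wherever the curvature is small
on average. This is our substitute for the Bishop-Gromov inequality. The error is
small at each scale, but the number of scales is unbounded, so it has to be
absorbed. We show that there is a definite gain except on annuli modelled on flat
cones $\R^{2n}/\Gamma$.

In Section~\ref{sec:necks} we join these annuli into necks. The order of $\Gamma$
is constant along a neck, and so a whole neck produces no more error than a
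single scale. This proves Theorem~\ref{thm:volume}. Necks play a similar role in
the non-collapsed setting of Anderson-Cheeger~\cite{AC91},
Tian-Viaclovsky~\cite{TV05} and Cheeger-Naber~\cite{CN15}, but here their number
and the orders of the groups may be unbounded. In Section~\ref{sec:pieces} we
construct the pieces and describe the collapsed part, and in
Section~\ref{sec:flow} we apply this to the Calabi flow.

Throughout the paper $N=2n\geqslant4$, and $B_r\subset\R^N$ is the ball of radius
$r$ about the origin, with Euclidean metric $g_0$. In
Sections~\ref{sec:charts}--\ref{sec:necks} constants depend only on $n$ and on
any parameters shown, and $A\approx B$ means $C^{-1}A\leqslant B\leqslant CA$. We
pass to subsequences without comment.

\section{Charts on a K\"ahler manifold}\label{sec:charts}

Let $(X,g)$ be a compact K\"ahler manifold of dimension $n\geqslant 2$.

\begin{defn}\label{defn:chart}
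A \emph{chart} of radius $r$ at $x$ is a smooth map $\Phi:B_r\to X$, not
necessarily injective, such that $\Phi(0)=x$ and
\[ |\Phi^*g-g_0|+r\,|\partial(\Phi^*g)|\leqslant 1/100. \]
We write $\sigma(x)$ for the supremum of the radii $r\leqslant1$ of charts at $x$.
\end{defn}

A chart is a local diffeomorphism, and any path from $\Phi(a)$ of length less
than $0.99(r-|a|)$ has a unique lift starting at $a$. Restricting charts to
smaller balls, we see that $\sigma$ is a positive 2-Lipschitz function. If two
such maps are related by $\Psi=\Phi\circ T$, then the transformation law for the
Christoffel symbols gives
\begin{equation}\label{eq:lift}
|\partial^2T|\leqslant C\left(|\partial(\Phi^*g)|+|\partial(\Psi^*g)|\right).
\end{equation}

We first estimate the multiplicity of a chart, by the argument of
Cheeger-Gromov-Taylor~\cite{CGT82}.

\begin{lem}\label{lem:mult}
Let $\Phi$ be a chart of radius $r$ at $x$, let $s\leqslant r/50$, and put
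$\nu=s^{-N}\Vol B(x,s)$. Every point of $X$ has at most $C/\nu$ preimages in
$B_{3s}$, and every point of $B(x,s)$ has at least $1/(C\nu)$. Moreover
$\Vol B(x,s)\leqslant C\Vol B(x,s/2)$.
\end{lem}
\begin{proof}
Let $m(s)$ be the number of preimages of $x$ in $B_s$. Lifting a path between $x$
and $y$ shows that any $y$ has at most $m(7s)$ preimages in $B_{3s}$, and at
least $m(s)$ if $y\in B(x,s)$. If $a\in B_{7s}$ is a preimage of $x$, then the
lift of $\Phi$ through itself taking $a$ to $0$ maps $B(a,s/4)$ injectively into
$B_{s/2}$. Boundedly many such balls cover all the preimages, so
$m(7s)\leqslant Cm(s/2)$. Integrating the number of preimages over $B(x,s)$ now
gives $m(s)\Vol B(x,s)\approx s^N$, and the lemma follows.
\end{proof}

The K\"ahler condition enters the proof of Theorem~\ref{thm:volume} only through
the next lemma.

\begin{lem}\label{lem:kahler}
Let $g_i$ be K\"ahler metrics on $B_1$, for complex structures $J_i$, which
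satisfy the inequality of Definition~\ref{defn:chart}. Suppose that
$\Vert\D S(g_i)\Vert_{L^n}\to0$. Then in harmonic coordinates on a ball of
definite radius the $g_i$ are bounded in $W^{2,p}$ for all $p<\infty$, and they
subconverge in $C^{1,\alpha}$ to a smooth extremal metric with
$|\Rm|\leqslant C$. If in addition $\Vert\Rm(g_i)\Vert_{L^n}\to0$, then the limit
is flat.
\end{lem}
\begin{proof}
The Christoffel symbols are bounded, so the curvature is bounded in $W^{-1,p}$,
and the $J_i$ are uniformly Lipschitz because they are parallel. The operator
$\D$ has injective symbol. Interior elliptic estimates and interpolation
therefore bound $S$ in $W^{2,n}\subset W^{1,2n}$ on smaller balls. The Ricci form
is closed and its codifferential is a multiple of $d^cS$. So the estimates for
$d+d^*$ bound it in $W^{1,2n}$, and hence in every $L^p$. Lipschitz metrics have
harmonic coordinates on a ball of definite radius, and in these coordinates the
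equation for the Ricci curvature gives the $W^{2,p}$ bound. The limit satisfies
$\D S=0$. Using Schauder estimates for the same three equations in turn, we bound
all its derivatives. The last statement holds because the curvature converges
weakly.
\end{proof}

\subsubsection*{The scale function}
We define
\begin{equation}\label{eq:rho}
\rho(x)=\min_{y\in X}\big(2\sigma(y)+d(x,y)\big).
\end{equation}
This function is 1-Lipschitz and $\sigma/2\leqslant\rho\leqslant2\sigma$. We
write $\hat d$ and $\hat B$ for distances and balls in the metric $\rho^{-2}g$,
for which $\log\rho$ is 1-Lipschitz. Let $\kappa=10^{-3}$, and set
\[ v(x)=\frac{\Vol B(x,\kappa\rho(x))}{\rho(x)^N},\qquad
E_R(x)=\int_{\hat B(x,R)}\left(1+|\Rm|^n+|\D S|^n\right)dV. \]
By Lemma~\ref{lem:mult} the volume is doubling at scales below $\kappa\rho$.
Using chains of balls we find that for $R\geqslant\kappa/100$
\begin{equation}\label{eq:harnack}
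v(y)\approx v(x)\ \text{ for }y\in\hat B(x,R),\qquad
\int_{\hat B(x,R)}\rho^{-N}dV\approx v(x),
\end{equation}
with constants depending on $R$.

Fix a maximal set of points $p_a$ at mutual $\hat d$-distance at least
$\kappa/10$. By doubling, any ball $\hat B(x,R)$ contains at most $C(R)$ of them,
so
\begin{equation}\label{eq:overlap}
\sum_aE_R(p_a)\leqslant C(R)E.
\end{equation}
Also fix a partition of unity $\chi_a$, with $\chi_a$ supported in
$\hat B(p_a,\kappa/2)$ and $\rho|\nabla\chi_a|\leqslant C$. Finally, for a
Lipschitz function $\chi$ let
\[ \ell(\chi)=-\int_X\langle\nabla\rho^{2-N},\nabla\chi\rangle\,dV. \]
This is the distribution $\Delta\rho^{2-N}$ applied to $\chi$. The quantities $v$
and $\ell$ do not change if we multiply all lengths, including $\rho$, by a
constant. We will deduce Theorem~\ref{thm:volume} from the identity $\ell(1)=0$.

\section{Flat limits}\label{sec:flat}

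In this section we consider a sequence of manifolds $(X_i,g_i)$. An
\emph{asymptotic chart} on an open set $W\subset\R^N$ is a sequence of smooth
maps $\Phi_i$ into $X_i$, defined on any given compact subset of $W$ for large
$i$, such that $\Phi_i^*g_i\to g_0$ in $C^1_{loc}$. Two asymptotic charts
\emph{agree} at a point if near it $\Psi_i=\Phi_i\circ T_i$ with
$T_i\to\mathrm{id}$ in $C^2$. If $\Phi_i(a)=\Psi_i(b)$, then by~(\ref{eq:lift})
the lifts taking $b$ to $a$ subconverge to a Euclidean isometry. So after
composing $\Psi_i$ with an isometry, the two charts agree at $a$.

\begin{lem}\label{lem:glue}
Let $\Phi_i$ and $\Psi_i$ be asymptotic charts on $W$ and $W'$. Suppose that
$W\cap W'$ is connected and simply connected, and that the charts agree at one of
its points. Then they agree at all its points, and there is an asymptotic chart
on $W\cup W'$ agreeing with both.
\end{lem}
\begin{proof}
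Continue the lifts $T_i$ along a path in $W\cap W'$. As long as they remain in a
compact subset of $W$, their second derivatives tend to zero by~(\ref{eq:lift}).
So they stay close to the identity, and for large $i$ they extend along the whole
path. The same applies to homotopies, so the $T_i$ are well defined and converge
to the identity on each compact subset of $W\cap W'$.

Given a compact set $K\subset W\cup W'$, choose a smooth function
$0\leqslant\chi\leqslant1$ with $K\cap\operatorname{supp}\chi\subset W'$ and
$K\cap\operatorname{supp}(1-\chi)\subset W$. Near $K$ we use the map which is
$\Phi_i$ where $\chi=0$, is $\Psi_i$ where $\chi=1$, and is
$\Phi_i\circ(\mathrm{id}+\chi\cdot(T_i-\mathrm{id}))$ in between. A diagonal
argument over $K$ completes the proof.
\end{proof}

We call a sequence $x_i\in X_i$ \emph{flat} if $E_R(x_i)/v(x_i)\to0$ for every
$R$. By~(\ref{eq:harnack}), a sequence at bounded $\hat d$-distance from a flat
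sequence is flat. Also $\rho(x_i)\to0$, since the integrand in $E_R$ is at least
1.

\begin{prop}\label{prop:ball}
Let $x_i$ be flat, and rescale so that $\rho(x_i)=1$. There is an asymptotic
chart on $B_1$ with $\Phi_i(0)=x_i$, such that $\rho\circ\Phi_i$ converges
locally uniformly and in $W^{1,2}_{loc}$ to a function $\rho_\infty$. The
function $\rho_\infty^{2-N}$ is subharmonic. If it is harmonic, then
$\rho_\infty(z)=|z-w|$ for some $w\in\partial B_1$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:mult}, the integral of $|\Rm|^n+|\D S|^n$ over a chart of
radius $\sigma(x_i)/1000$ is at most $CE_1(x_i)/v(x_i)$. Scaling the metric up
does not increase this integral. So Lemma~\ref{lem:kahler} gives an asymptotic
chart on a ball of definite radius.

To enlarge it, fix $R_0<1$ and suppose that we have an asymptotic chart on $B_R$
with $R<R_0$. For $a\in B_R$ the sequence $\Phi_i(a)$ is flat, and
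$\rho(\Phi_i(a))\geqslant1-R_0$ for large $i$. So there is an asymptotic chart on
$B(a,c)$ agreeing with ours at $a$, where $c$ depends only on $R_0$. For small
$s>0$ choose unit vectors $\xi_1,\ldots,\xi_m$ so dense that the half-spaces
$H_j=\{\langle z,\xi_j\rangle<R-s\}$ have intersection contained in $B_R$. Put
\[ K_j=B_{R+s}\cap\bigcap_{l>j}H_l,\qquad a_j=(R-2s)\xi_j\in K_0. \]
If $s$ is small enough, depending only on $c$, then $B_{R+s}\setminus H_j$ lies
in $B(a_j,c)$. Thus $K_j$ is the union of the convex sets $K_{j-1}$ and
$K_j\cap B(a_j,c)$. By Lemma~\ref{lem:glue} we can extend the chart step by step
from $K_0\subset B_R$ to $K_m=B_{R+s}$. Repeating this we reach $B_{R_0}$, and a
diagonal argument gives $B_1$. Small translations restore the condition
$\Phi_i(0)=x_i$.

In particular any flat sequence has $\sigma\geqslant3\rho/4$ for large $i$. Let
$y_i$ achieve the minimum in~(\ref{eq:rho}) for $x_i$. Then
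$\rho(y_i)=2\sigma(y_i)$, so no subsequence of $y_i$ is flat. Since $\rho$
decreases at unit speed along a minimal geodesic from $x_i$ to $y_i$, we have
$\hat d(x_i,y_i)\leqslant-\log\rho(y_i)$. It follows that $\rho(y_i)\to0$.
Lifting these geodesics, we obtain for each $\theta<1$ a point $w_\theta$ with
$|w_\theta|\leqslant\theta$ and $\rho_\infty(w_\theta)=1-\theta$. The limit
$\rho_\infty$ is 1-Lipschitz, so letting $\theta\to1$ we find
$w\in\partial B_1$ such that
\[ \rho_\infty(z)\leqslant|z-w|,\quad\text{with equality at }z=0. \]

So the harmonic function $|z-w|^{2-N}$ touches $\rho_\infty^{2-N}$ from below at
the origin. If $\rho_\infty^{2-N}$ is harmonic, then the two coincide by the
strong maximum principle. Applying the same argument to the flat sequences
$\Phi_i(z)$, we get such a barrier at every point of $B_1$. This shows that
$\rho_\infty^{2-N}$ is subharmonic, and also that $|\nabla\rho_\infty|=1$ almost
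everywhere. Since $|\nabla\rho|\leqslant1$, the weak convergence of the gradients
is then strong.
\end{proof}

Next we transfer this information from the chart back to the manifold.

\begin{lem}\label{lem:ell}
In the setting of Proposition~\ref{prop:ball} let $\mu=\Delta\rho_\infty^{2-N}$.
Suppose that $\eta_i:X_i\to[0,1]$ is supported in $\hat B(x_i,\kappa/2)$ and that
$\rho|\nabla\eta_i|$ is uniformly bounded. Then
\[ \ell(\eta_i)/v(x_i)\to\int\zeta\,d\mu \]
for a continuous function $\zeta\geqslant0$ with compact support in $B_1$. If
$\eta_i(y_i)$ is bounded away from zero, then $y_i=\Phi_i(z_i)$ with $z_i\to z$
and $\zeta(z)>0$.
\end{lem}
\begin{proof}
Let $\beta\geqslant0$ be a smooth function supported in $B_{6\kappa}$ and equal
to 1 on $B_{3\kappa}$. Let $\beta_i(y)$ be $v(x_i)$ times the sum of $\beta$ over
$\Phi_i^{-1}(y)$. By Lemma~\ref{lem:mult} we have $\beta_i\approx1$ and
$|\nabla\beta_i|\leqslant C$ on $B(x_i,\kappa)$. So the functions
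$\zeta_i=\beta\cdot(\eta_i/\beta_i)\circ\Phi_i$ are uniformly Lipschitz. The sum
of $\zeta_i$ over $\Phi_i^{-1}(y)$ is $\eta_i(y)/v(x_i)$, and hence
\[ \frac{\ell(\eta_i)}{v(x_i)}
=-\int_{B_1}\langle\nabla(\rho\circ\Phi_i)^{2-N},\nabla\zeta_i\rangle, \]
computed in the metric $\Phi_i^*g_i$. Take $\zeta=\lim\zeta_i$. The first
gradient converges strongly and the second weakly, which gives the formula. For
the last statement choose $z_i\in B_{3\kappa}$.
\end{proof}

As a consequence, for any $K,\tau>0$ there is an $R$ such that
\begin{equation}\label{eq:lower}
\ell(\eta)\geqslant-\tau v(x)-R\,E_R(x)
\end{equation}
whenever $\eta:X\to[0,1]$ is supported in $\hat B(x,\kappa/2)$ and
$\rho|\nabla\eta|\leqslant K$. Indeed, we always have
$|\ell(\eta)|\leqslant CKv(x)$. So counterexamples with $R\to\infty$ would form a
flat sequence, and this contradicts the lemma since $\mu\geqslant 0$.

We now describe the case of equality. Call a flat sequence $x_i$ \emph{rigid} if
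$\limsup\ell(\chi_{a_i})/v(x_i)\leqslant0$ whenever $\hat d(p_{a_i},x_i)$ is
bounded.

\begin{prop}\label{prop:rigid}
Let $x_i$ be rigid, and rescale so that $\rho(x_i)=1$. For any $\Lambda>1$ there
is an asymptotic chart on $B_\Lambda\setminus\{0\}$ such that
$\rho\circ\Phi_i\to|z|$, locally uniformly and in $W^{1,2}_{loc}$, and
$x_i=\Phi_i(z_i)$ with $|z_i|\to1$.
\end{prop}
\begin{proof}
Let $y_i$ be at bounded $\hat d$-distance from $x_i$, and choose $a_i$ with
$\chi_{a_i}(y_i)\geqslant1/C$. Applying Lemma~\ref{lem:ell} to $\chi_{a_i}$ we
get $\int\zeta\,d\mu=0$. So the limit of $\rho^{2-N}$ is harmonic near the point
corresponding to $y_i$, and by lifting this does not depend on the chart used.
Therefore the limit of $\rho^{2-N}$ is harmonic in all the charts below.

For $b\neq0$ write $U_b=B(b,|b|)=\{|z|^2<2\langle z,b\rangle\}$. After a
translation, Proposition~\ref{prop:ball} gives an asymptotic chart on some $U_b$
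with $\Phi_i(b)=x_i$ and $\rho\circ\Phi_i\to|z|$. If $b'\in U_b$, then the same
proposition applied to $\Phi_i(b')$ gives a chart on $U_{b'}$, and by
Lemma~\ref{lem:glue} we can take it to agree with the first on $U_b\cap U_{b'}$.
In the new chart $\rho$ again converges to $|z|$, by unique continuation of
harmonic functions. In this way we can move $b$, in small steps, along any path
in $\R^N\setminus\{0\}$.

First move $b$ radially to a point $b_0$ with $|b_0|=N\Lambda$. Let
$b_0,\ldots,b_N$ be the vertices of a regular simplex centred at the origin. The
balls $U_{b_j}$ cover $B_\Lambda\setminus\{0\}$. Moving along the shorter
circular arc from $b_0$ to $b_j$ gives a chart on $U_{b_j}$. All the balls along
this arc contain a fixed small multiple of $b_0+b_j$, so the charts on $U_{b_0}$
and $U_{b_j}$ agree at that point.

Any $N$ of the balls $U_{b_j}$ have a common point, but all $N+1$ of them do not.
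Hence
\[ U_{b_j}\cap(U_{b_0}\cup\dots\cup U_{b_{j-1}}) \]
is star-shaped for $j<N$. For $j=N$ it is homotopy equivalent to $S^{N-2}$ by the
nerve theorem, and so it is simply connected because $N\geqslant4$. We can
therefore glue the charts one at a time, using Lemma~\ref{lem:glue}.
\end{proof}

\section{Necks and the volume estimate}\label{sec:necks}

Fix a small $\delta>0$ depending only on $n$. We call a point $x$ \emph{conical}
if it lies in the image of a smooth map
$\Phi:\{2^{-10}\rho(x)<|z|<2^{10}\rho(x)\}\to X$ such that
\[ |\Phi^*g-g_0|+|z|\,|\partial(\Phi^*g)|
+\left|\frac{\rho\circ\Phi}{|z|}-1\right|\leqslant\delta. \]
We call $\Phi$ a \emph{conical chart}. There is a constant $L$ such that at every
point which is not conical
\begin{equation}\label{eq:gain}
v(x)\leqslant L\Big(E_L(x)+\sum_{\hat d(p_a,x)\leqslant L}\ell(\chi_a)^+\Big),
\end{equation}
where ${}^+$ denotes the positive part. Otherwise, letting $L\to\infty$, we would
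get a rigid sequence of points which are not conical, contradicting
Proposition~\ref{prop:rigid}.

\subsubsection*{Shells and their degrees}
Write $h=\log_2\rho$. A \emph{shell} of level $j\in\mathbf{Z}$ is a non-empty
intersection of $\{|h-j|<1\}$ with a connected component of $\{|h-j|<2\}$. For a
shell $\Sigma$ of level $j$, let $\chi_\Sigma$ be $1-|h-j|$ on $\Sigma$ and zero
elsewhere. These functions form a partition of unity with
$\rho|\nabla\chi_\Sigma|\leqslant2$, and each point lies in at most two shells.

Call a shell $\Sigma$ \emph{conical} if it contains a conical point $x$. Let
$\Phi$ be a conical chart for $x$, and let $\Omega$ be the component of
$\{|h-j|<6\}$ containing $x$. Since $\rho\circ\Phi$ is close to $|z|$, the local
diffeomorphism $\Phi^{-1}(\Omega)\to\Omega$ is proper. So it is a finite
covering, and we call its degree $k$ the \emph{degree} of $\Sigma$. The following
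facts can be read off from this covering.
\begin{itemize}
\item The shell $\Sigma$ meets exactly one shell of each level $j\pm1$, namely
the part of $\Omega$ where $|h-(j\pm1)|<1$. We call these its \emph{neighbours}.
The union of the three shells has $\hat d$-diameter at most 10.
\item We have $\int_\Sigma\rho^{-N}dV\approx1/k$, and $v\approx1/k$ on $\Sigma$.
\end{itemize}

The degree does not depend on the chart, and neighbouring conical shells have the
same degree. To see this let $\Phi'$ be a second chart, of degree $k'$. Its
restriction to the simply connected annulus $\{|\log_2|z|-j|<2\}$ lifts through
$\Phi$. By~(\ref{eq:lift}) the lift is $C^1$-close to an isometry if $\delta$ is
small, so it is injective. Counting the preimages of a point common to the two
shells gives $k'\leqslant k$, and by symmetry $k'=k$.

A \emph{chain} is a sequence $\Sigma_p,\ldots,\Sigma_q$ of successively
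neighbouring conical shells, indexed by their levels. It has a well defined
degree $k$. For $p-1\leqslant j\leqslant q$ we define the flux
\[ F_j=\frac{N-2}{\log2}\int_{\Sigma_j\cap\Sigma_{j+1}}
|\nabla\rho|^2\rho^{-N}dV, \]
where $\Sigma_{p-1}$ and $\Sigma_{q+1}$ are the neighbours at the two ends. Then
\begin{equation}\label{eq:flux}
0\leqslant kF_j\leqslant C,\qquad \ell(\chi_{\Sigma_j})=F_{j-1}-F_j.
\end{equation}
On an exact cone $kF_j$ would equal $F_*=(N-2)\Vol(S^{N-1})$.

\begin{lem}\label{lem:exact}
Suppose that we have chains in $X_i$, of degrees $k_i$, which extend arbitrarily
far in both directions from a level $j_i$. Suppose that $x_i\in\Sigma_{j_i}$ is
flat, and that $k_i\ell(\chi_{\Sigma_{j_i+m}})\to0$ for each fixed
$m\in\mathbf{Z}$. Then $x_i$ is rigid and $k_iF_{j_i}\to F_*$.
\end{lem}
\begin{proof}
Let $\hat d(p_{a_i},x_i)$ be bounded. For a large fixed $m_0$ the function
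$\eta_i=\sum_{|m|\leqslant m_0}\chi_{\Sigma_{j_i+m}}$ equals 1 on the support of
$\chi_{a_i}$. Applying~(\ref{eq:lower}) to the products of
$\eta_i-\chi_{a_i}\geqslant0$ with the functions $\chi_a$, we get
\[ \ell(\chi_{a_i})\leqslant\ell(\eta_i)+o(v(x_i))=o(v(x_i)). \]
So $x_i$ is rigid. For large $i$ the maps given by Proposition~\ref{prop:rigid}
are conical charts, and therefore they have degree $k_i$. Computing $F_{j_i}$ in
these charts gives the limit.
\end{proof}

The next lemma is the key point. It says that~(\ref{eq:lower}) holds for a whole
chain, with an error independent of its length.

\begin{lem}\label{lem:chain}
For each $\tau>0$ there is an $R$ with the following property. For any chain
$\Sigma_p,\ldots,\Sigma_q$ of degree $k$, and any $x\in\Sigma_p$ and
$x'\in\Sigma_q$,
\[ \sum_{j=p}^q\ell(\chi_{\Sigma_j})=F_{p-1}-F_q\geqslant
-\frac{\tau}{k}-R\big(E_R(x)+E_R(x')\big). \]
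\end{lem}
\begin{proof}
Suppose not, and take counterexamples with $R\to\infty$. We omit the index $i$.
Then $k(F_{p-1}-F_q)\leqslant-\tau$, and by~(\ref{eq:flux}) the sequences $x$ and
$x'$ are flat. If $q-p$ is bounded then this contradicts~(\ref{eq:lower}), so we
can assume that $q-p\to\infty$.

For $m\geqslant0$ let $\phi_m=\lim kF_{p-1+m}$. These numbers are non-negative,
and by~(\ref{eq:lower}) they are non-increasing, so $\phi_m-\phi_{m+1}\to0$. If
$m_i\to\infty$ slowly enough, then Lemma~\ref{lem:exact} applies at the levels
$p+m_i$. It shows that $\phi_m\to F_*$, and hence
\[ \lim kF_{p-1}=\phi_0\geqslant F_*. \]
At the other end the numbers $\lim kF_{q-m}$ are bounded and non-decreasing in
$m$. They converge to $F_*$ for the same reason, so $\lim kF_q\leqslant F_*$.
This is a contradiction.
\end{proof}

\subsubsection*{The decomposition}
Let $A$ be the set of points which are not conical. It is non-empty, since it
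contains the minima of $\rho$. Write $d_A$ for the $\hat d$-distance to $A$, and
let
\[ G=\{d_A\leqslant L+20\}. \]
We call a shell \emph{deep} if $d_A>L+1$ on it. Deep shells are conical, and we
call a maximal chain of deep shells a \emph{neck}. By the diameter bound, any
shell which meets $\{d_A>L+11\}$ is deep, so $G$ and the necks cover $X$. The end
shells of a neck have a neighbour which is not deep, so they lie in $G$.

\begin{prop}\label{prop:decomp}
Writing $k_{\mathcal N}$ for the degree of a neck $\mathcal N$, we have
\[ \int_G\rho^{-N}dV+\sum_{\mathcal N}\frac1{k_{\mathcal N}}\leqslant CE. \]
\end{prop}
\begin{proof}
Let $V=\int_G\rho^{-N}dV$. Integrating over the end shells gives
\begin{equation}\label{eq:necksum}
\sum_{\mathcal N}1/k_{\mathcal N}\leqslant CV,
\end{equation}
so it is enough to bound $V$. Let $I=\{a:d_A(p_a)\leqslant L\}$. We
sum~(\ref{eq:gain}) over a maximal subset of $A$ with mutual $\hat d$-distances
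at least 1. Using~(\ref{eq:harnack}) and bounded overlap, this gives
\begin{equation}\label{eq:V}
V\leqslant CE+C\sum_{a\in I}\ell(\chi_a)^+.
\end{equation}

Let $\chi_{\mathcal N}$ be the sum of the $\chi_\Sigma$ over the shells of
$\mathcal N$, and define $\psi$ by
\[ 1=\sum_{a\in I}\chi_a+\sum_{\mathcal N}\chi_{\mathcal N}+\psi. \]
The first sum vanishes where $d_A>L+1$ and the second vanishes where
$d_A\leqslant L+1$, so $0\leqslant\psi\leqslant1$. Also
$\rho|\nabla\psi|\leqslant C$, and $\psi=0$ where $d_A>L+11$. Since $\ell(1)=0$,
\[ \sum_{a\in I}\ell(\chi_a)+\sum_a\ell(\psi\chi_a)
+\sum_{\mathcal N}\ell(\chi_{\mathcal N})=0. \]

Given $\tau>0$, we bound the negative terms in the first two sums
by~(\ref{eq:lower}), and those in the third by Lemma~\ref{lem:chain}. The points
$p_a$ which occur have $d_A(p_a)\leqslant L+12$, so the sum of $v(p_a)$ over them
is at most $CV$. Each end shell contains one of the points $p_a$, which we use as
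$x$ or $x'$. By~(\ref{eq:overlap}) and~(\ref{eq:necksum}), the negative terms
have total size at most $C\tau V+C(\tau)E$, where the first constant is
independent of $\tau$. The positive terms have the same total, so~(\ref{eq:V})
gives
\[ V\leqslant C\tau V+C(\tau)E. \]
Since $V$ is finite, the result follows by choosing $\tau$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
For any $r$ the set $\{r/2<\rho\leqslant r\}$ meets at most three shells of each
neck. So by Proposition~\ref{prop:decomp} the integral of $\rho^{-N}$ over this
set is at most $CE$, and its volume is at most $CEr^N$. We sum over the radii
$2^{-m}r$ and use $\rho\leqslant2\sigma$.
\end{proof}

\section{The pieces and the collapsed part}\label{sec:pieces}

We can now prove a general compactness theorem. It applies in particular to
sequences of extremal metrics with bounded volume and bounded $\int|\Rm|^n$.

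\begin{thm}\label{thm:compact}
Let $(X_i,g_i)$ be compact K\"ahler manifolds of dimension $n\geqslant2$ with
\[ \int_{X_i}\left(1+|\Rm|^n\right)dV\leqslant\Lambda,\qquad
\int_{X_i}|\D S|^n\,dV\to0. \]
Then along a subsequence the three conclusions of Theorem~\ref{thm:main} hold,
with $X_i$ in place of $X$, with $M$ of dimension $n$, and with $r^{2n}$ in place
of $r^4$.
\end{thm}

The proof takes up the rest of this section, in which constants may also depend
on $\Lambda$.

\subsubsection*{The pieces}
Let $X_i(\epsilon)=\{\rho\geqslant\epsilon,\ v\geqslant\epsilon\}$.
By~(\ref{eq:harnack}), any $\hat d$-neighbourhood of $X_i(\epsilon)$ of fixed
radius lies in some $X_i(\epsilon')$. At points of $X_i(\epsilon)$ the charts of
radius $\sigma/1000$ have bounded multiplicity by Lemma~\ref{lem:mult}, so
Lemma~\ref{lem:kahler} applies to them after rescaling. Thus near these points
the curvature is bounded in every $L^p$, and small balls have
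$\Vol B(y,s)\geqslant c(\epsilon)s^N$.

These two facts give a lower bound for the $W^{2,p}$ harmonic radius, by
Anderson's argument (see~\cite{And90}, \cite{Pet97}). Indeed, otherwise rescaling
at points where this radius is almost minimal would produce a complete flat
manifold with Euclidean volume growth other than $\R^N$.

The volume bound shows that $X_i(\epsilon)$ is covered by boundedly many harmonic
coordinate balls. The usual Cheeger-Gromov construction, with a diagonal argument
as $\epsilon\to0$, now produces $M$, $M_i$ and $f_i$ as in the first conclusion.
Each compact subset of $M$ is eventually mapped into some $X_i(\epsilon)$, and
each $X_i(\epsilon)$ eventually lies in the image of a fixed compact set.

We can assume that $\rho\circ f_i$ converges to a 1-Lipschitz function $\rho$ on
$M$. The metric $\rho^{-2}g$ is complete, by the remark on
$\hat d$-neighbourhoods above. Lemma~\ref{lem:kahler} shows that $M$ is smooth
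and extremal, and that $|\Rm|\leqslant C\rho^{-2}$.

\subsubsection*{The ends}
If a unit speed geodesic $\gamma$ in $M$ ceases to exist at time $t_*$, then
$\rho(\gamma(t))\to0$ because $\rho^{-2}g$ is complete. Hence
$\rho(\gamma(t))\leqslant t_*-t$. Fix $0<a<b$, and let $m$ be the Liouville
measure of the set of unit vectors for which $a<t_*\leqslant b$. For $r<a$ each
of these geodesics spends time at least $r$ in $\{\rho\leqslant r\}$. The
geodesic flow preserves the measure, so by Theorem~\ref{thm:volume}
\[ mr\leqslant Cb\Vol\{\rho\leqslant r\}\leqslant Cb\,r^N. \]
Letting $r\to0$ gives $m=0$, so almost every geodesic is defined for all time.

Since $|\Rm|\leqslant C\rho^{-2}$, a lower bound for the ratio of the injectivity
radius to $\rho$ gives a lower bound for $v$. So to prove the second conclusion
we fix $\epsilon$ and study the limit of the sets
$\{v\geqslant\epsilon\}\subset X_i$. By Proposition~\ref{prop:decomp}
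and~(\ref{eq:harnack}), these sets are covered by boundedly many $\hat d$-balls
of radius 1 and boundedly many necks of bounded degree. On each ball or neck $v$
is bounded below. If $\rho\to0$ uniformly on it, then it contributes nothing to
$M$. If $\rho$ is bounded below on it, then it converges to a relatively compact
subset of $M$.

In the remaining case we have necks with a fixed degree $k$ and a fixed top
level, whose bottom levels tend to $-\infty$. Their shells converge to subsets of
$M$. The union of these is an end at finite distance, on which $\rho\to0$. We can
assume that the fluxes at each level $j$ have a limit $F_j$, and that the
integrals of $1+|\Rm|^n+|\D S|^n$ over the shells have limits $e_j$. The $e_j$
are summable, so Lemma~\ref{lem:chain} gives
\[ F_j-F_{j'}\geqslant-o(1)\quad\text{for }j<j',\text{ as }j'\to-\infty. \]
Since the $F_j$ are bounded, they converge as $j\to-\infty$.

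Now take any levels $j\to-\infty$, and for each of them take $i$ sufficiently
large. Then Lemma~\ref{lem:exact} and Proposition~\ref{prop:rigid} apply. So the
rescaled annuli of the end have $k$-fold covers converging to a Euclidean
annulus. The deck transformations converge to linear isometries. They form a
group $\Gamma$ of order $k$, which acts freely because the injectivity radius on
the end is at least a fixed multiple of $\rho$. The groups for overlapping annuli
are conjugate, so this is an orbifold end.

\subsubsection*{The collapsed part}
Fix $r>0$, and let $K$ be a large constant depending only on $n$. Choose
$\eta_i\to0$ with $\eta_i>0$ and $\int|\D S|^n\leqslant\eta_i^2$. Let $Z_i$ be
the union of $\{\sigma\leqslant Kr\}$ and the set of points $x$ where
\[ \sigma(x)>Kr,\qquad
\int_{B(x,Kr/100)}|\D S|^n\,dV>\eta_i\Vol B(x,Kr/100). \]
The first set has volume at most $Cr^N$ by Theorem~\ref{thm:volume}. The second
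has volume at most $C\eta_i$, by doubling and the Vitali covering lemma.

Let $x_i\in Y_i$. These points leave every $X_i(\epsilon)$, while
$\sigma(x_i)>Kr$. Hence $v(x_i)\to0$ and $\Vol B(x_i,r)\to0$. By
Lemma~\ref{lem:mult}, the integral of $|\D S|^n$ over a chart of radius $Kr/1000$
at $x_i$ is at most $C\eta_i$. So by Lemma~\ref{lem:kahler} the pulled back
metrics subconverge to an extremal metric. If $K$ is large then this holds on a
ball of radius $10r$, and we work on $B=B_{2r}$, whose image contains $B(x_i,r)$.

Since $v(x_i)\to0$, the number of preimages of $x_i$ in any fixed ball about the
origin tends to infinity. Each gives a deck transformation, which is a
holomorphic isometry of the pulled back metric. Choosing two with nearby 1-jets
and composing one with the inverse of the other, we get deck transformations
$T_i\neq\mathrm{id}$ with $T_i\to\mathrm{id}$ in $C^1(B)$. The powers of $T_i$
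cannot all stay $C^1$-close to the identity. If they did, then a limit $u$ of
their averages would be an injective map with $u\circ T_i=u$. Taking the first
power to leave a given small neighbourhood of the identity, we find non-trivial
holomorphic isometries of the limit which are arbitrarily close to the identity.
So the limit has a non-zero holomorphic Killing field.

Finally we show that there is a $v_0>0$, depending only on $n$, such that a
neighbourhood of $\{v\leqslant v_0\}$ has an $F$-structure of positive rank. This
set contains $Y_i$ for large $i$. Choose a smooth $\tilde\rho\approx\rho$ with
$|\nabla\tilde\rho|\leqslant2$. The metric $\tilde\rho^{-2}g_i$ has immersed
charts of uniform size with uniform $C^1$ bounds at every point. It therefore has
immersed harmonic charts with uniform $C^\alpha$ bounds. By the smoothing theorem
of Petersen-Wei-Ye~\cite{PWY99}, such a metric is uniformly equivalent to one
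with uniformly bounded curvature. Where $v$ is small, the new metric has small
injectivity radius. By Cheeger-Gromov~\cite{CG90}, in a complete manifold of
bounded curvature the set where the injectivity radius is sufficiently small has
a neighbourhood with an $F$-structure of positive rank. This completes the proof
of Theorem~\ref{thm:compact}.

\section{The Calabi flow}\label{sec:flow}

The only deep fact about the flow that we need is the main theorem
of~\cite{LT26}: on a compact K\"ahler surface the Calabi flow from any smooth
K\"ahler metric exists and is smooth for all $t\geqslant0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Along the flow the volume is constant, and by Calabi's
computation~\cite{Cal82}
\[ \frac{d}{dt}\int_XS^2\,dV=-c\int_X|\D S|^2\,dV, \]
where $c>0$ is a normalising constant. In a fixed K\"ahler class $\int|\Rm|^2$
differs from a multiple of $\int S^2$ by a topological constant, so it is
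uniformly bounded along the flow. Moreover $\Vert\D S\Vert^2_{L^2}$ is integrable
in time. We can therefore choose a positive function $\epsilon(t)\to0$ such that
$\Vert\D S\Vert^2_{L^2}/\epsilon(t)$ is still integrable. The set
\[ T=\left\{t\,:\,\Vert\D S(g_t)\Vert^2_{L^2}>\epsilon(t)\right\} \]
then has finite measure. Any sequence $t_i\to\infty$ outside $T$ satisfies the
hypotheses of Theorem~\ref{thm:compact} with $n=2$.
\end{proof}

\begin{rem}
Suppose that the Ricci curvature of the $g_i$ is uniformly bounded below. Then by
the Bishop-Gromov inequality $v$ is bounded below on bounded subsets of each
component of $M$. So such subsets lie in the union of a compact set and finitely
many orbifold ends, and each piece becomes a complete metric space when we add
one point for each orbifold end. It would be interesting to know whether this is
always the case.
\end{rem}

\end{document}
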